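\documentclass[12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\hh}{\mathfrak h}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\mes}{mes}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assum}[lemma]{Assumption}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cl}[lemma]{Claim}
\newtheorem{cor}[lemma]{Corollary}

\begin{document}

\title{Absolutely continuous spectrum of randomly stacked crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Schr\"odinger operator with a periodic potential has purely absolutely continuous spectrum. For potentials periodic in only some of the variables, the available results require a constant or periodic limit in the other ones. We allow any bounded dependence on the other variables, and show that for almost every strength of a defect there are no eigenvalues, while all guided states are absolutely continuous and move ballistically. If there is one non-periodic direction and the potential is stationary in it, the whole spectrum is absolutely continuous. In particular, a stack of periodic layers with bounded, independent, identically and absolutely continuously distributed couplings almost surely has purely absolutely continuous spectrum and ballistic transport, in every dimension, at all energies and at any disorder.
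\end{abstract}

\section{Introduction}
Let $m,d\ge1$, and denote the points of $\R^m\times\R^d$ by $(x,y)$. Call a function \emph{partially periodic} if it is $\Z^d$-periodic in $y$. We study the operators
\[ H_t=-\Delta+V+tU\quad\text{on } L^2(\R^{m+d})~,\qquad t\in\R~,\]
where $V$ and $U$ are bounded, real and partially periodic, and the defect $U\geq0$ vanishes for large $|x|$. The motivating example is the random potential
\begin{equation}\label{eq:alloy}
V_\omega(x,y)=V_{\rm per}(x,y)+\sum_{n\in\Z^m}\omega_nU(x-n,y)~,
\end{equation}
in which $V_{\rm per}$ is bounded, real and $\Z^{m+d}$-periodic, and the $\omega_n$ are bounded, independent and identically distributed. For $m=1$ it describes a stack of crystalline layers, and for $m=2$, $d=1$ a bundle of periodically modulated filaments.

The Floquet transform in $y$ turns $H_t$ into the direct integral, over $k\in[0,2\pi)^d$, of the operators
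\[ H_t(k)=-\Delta_x+(-i\nabla_y+k)^2+V+tU\quad\text{on }\hh=L^2(\mathcal C)~,\qquad \mathcal C=\R^m\times(\R/\Z)^d~.\]
Integrating the pure point, absolutely continuous and singular continuous subspaces of these fibres, we obtain an $H_t$-invariant decomposition
\[ L^2(\R^{m+d})=\mathcal H_t^{\rm pp}\oplus\mathcal H_t^{\rm ac}\oplus\mathcal H_t^{\rm sc}~.\]
The elements of $\mathcal H_t^{\rm pp}$ are called \emph{guided states}. The restriction of $H_t$ to $\mathcal H_t^{\rm ac}$ is absolutely continuous. Its spectral type on the other two subspaces depends on how the spectra of the fibres move with $k$.

For fully periodic potentials, absolute continuity is a theorem of Thomas \cite{Th}, and ballistic transport was established by Asch and Knauf \cite{AK}. How much of this survives under partial periodicity is a long-standing question; see Kuchment \cite[Section 9.4]{Ku}. Guided states were studied by Davies and Simon \cite{DS}. Filonov and Klopp \cite{FK} proved absolute continuity for potentials decaying superexponentially in $x$, and Filonov \cite{F19} excluded eigenvalues under short-range decay. For a line defect in a planar crystal, eigenvalues were excluded by Hoang and Radosz \cite{HR}, and absolute continuity was proved by Filonov \cite{F18}. Ballistic motion of guided states, for potentials compactly supported in $x$, was recently obtained by Black, Damanik, Malinovitch and Young \cite{BDMY} on $\Z^2$, and by the same authors with Kuchment \cite{BDKMY} in the continuum. The closest result with disorder known to us is due to Leschke, Warzel and Weichlein \cite{LWW}. It concerns random magnetic fields of non-zero mean which depend on one coordinate, and there the fibres have discrete spectrum.

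These results on absolute continuity and transport rest on analytic dependence on $k$ at real energies. For (\ref{eq:alloy}) this is not available. The fibres are random operators, and their eigenvalues are expected to be dense in the spectrum (cf.\ \cite{KLS} for lattice strips), so that there are no isolated bands to continue. An estimate at a fixed energy does not help either, since the group velocity has to be computed at the eigenvalues themselves. As far as we know, even the absence of eigenvalues has been open for (\ref{eq:alloy}), unless the variables separate.

\medskip
Here we settle the problem for stacks with absolutely continuous disorder. Most of the argument is deterministic, and uses only the following.

\begin{assum}\label{assum}
The functions $V$ and $U$ are real, bounded and partially periodic. Moreover, $U\ge0$, $U=0$ for $|x|\ge M$ with some $M\in\mathbb N$, and $U>0$ almost everywhere on some non-empty open set.
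\end{assum}

\begin{thm}\label{thm:1}
Under Assumption~\ref{assum}, for Lebesgue-almost every $t$ the operator $H_t$ has no eigenvalues, and its restriction to $\mathcal H_t^{\rm pp}$ is purely absolutely continuous.
\end{thm}
\noindent Thus, for these $t$, the spectrum is purely absolutely continuous in every interval in which almost all fibres have no singular continuous spectrum. This includes every gap of $-\Delta+V$. Guided states also move as their name suggests:

\begin{thm}\label{thm:2}
Under Assumption~\ref{assum}, the following holds for almost every $t$. Let $\psi\in\mathcal H_t^{\rm pp}$, $\|\psi\|=1$, and let $(\mathbf x_\tau,\mathbf y_\tau)$ be a random point with density $|e^{-i\tau H_t}\psi|^2$. Then the family $(\mathbf x_\tau)_{\tau\in\R}$ is tight, and, as $\tau\to\infty$, $\mathbf y_\tau/\tau$ converges in distribution to a vector which is almost surely non-zero.
\end{thm}

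For $m=1$, call a jointly measurable, uniformly bounded family of real partially periodic potentials $V_\omega$ \emph{stationary} if $V_\omega(x+1,y)=V_{\theta\omega}(x,y)$, where $\theta$ is an invertible measure-preserving transformation of a probability space $(\Omega,\mathbb P)$. Periodic, quasi-periodic and random stacks are all of this form.

\begin{thm}\label{thm:3}
Let $m=1$, let $V_\omega$ be stationary, and let $U$ satisfy Assumption~\ref{assum}. For almost every $\omega$ and almost every $t$, the operator $H=-\Delta+V_\omega+tU$ has purely absolutely continuous spectrum, and every $\psi\in L^2(\R^{1+d})$ escapes ballistically:
\begin{equation}\label{eq:ball}
\lim_{\delta\to0}\limsup_{T\to\infty}\frac1T\int_0^T\big\|\one_{\{|(x,y)|\le\delta T\}}\,e^{-i\tau H}\psi\big\|^2\,d\tau=0~.
\end{equation}
\end{thm}
\noindent In the random case the parameter $t$ is absorbed into the disorder.

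\begin{cor}\label{cor}
Let $V_\omega$ be given by (\ref{eq:alloy}), with $U$ as in Assumption~\ref{assum} and an absolutely continuous distribution of $\omega_0$. For any $m,d\geq1$, the operator $-\Delta+V_\omega$ almost surely has no eigenvalues. If $m=1$, then almost surely its spectrum is purely absolutely continuous and (\ref{eq:ball}) holds for all $\psi$.
\end{cor}

The main point is that having an eigenvalue with zero group velocity is a condition of codimension two on $(k,t,E)$, which therefore disappears after projection to $(k,t)$. The eigenvalues, dense or not, lie on countably many Lipschitz graphs. An individual eigenvalue has no analytic continuation, but it emits a holomorphic branch into a triangle of complex couplings. If the velocity vanished on a set of positive measure, Privalov's theorem would force such a branch to be independent of $k$. By subharmonicity, the branch would then reach energies at which Thomas's estimate rules this out. The passage from Lipschitz eigenvalue branches to absolutely continuous spectrum is familiar from quasi-periodic operators; see e.g.\ Kr\"uger \cite{Kr}.

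Section~\ref{s:prelim} contains the tools, and Sections~\ref{s:1} and \ref{s:2} the proofs of Theorems~\ref{thm:1} and \ref{thm:2}. In Section~\ref{s:flux} we show that, on a stationary cylinder and at almost every energy, outgoing solutions which carry no flux are square-integrable. Theorem~\ref{thm:3} and the corollary are deduced from this in Section~\ref{s:3}.

\medskip
Two limitations should be mentioned. We say nothing about the exceptional null set of $t$, so Bernoulli couplings are not covered. Also, for $m\ge2$ we do not exclude singular continuous spectrum arising from $\mathcal H_t^{\rm sc}$.

\section{Preliminaries}\label{s:prelim}

\paragraph{The fibre operators} Write $p=(k,t)$, $H(p)=H_t(k)$, $B=U^{1/2}$, and let $v=2(-i\nabla_y+k)$ be the velocity, with components $v_1,\dots,v_d$. For all complex $p$, the domain of $H(p)$ is the Sobolev space $\mathcal D=H^2(\mathcal C)$, and
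\begin{equation}\label{eq:expand}
H(p+(h,s))=H(p)+h\cdot v+h\cdot h+sU~.
\end{equation}
Thus $H(p)$ is a holomorphic family of type (A) in the sense of Kato \cite{Ka}. The operator $B:\mathcal D\to\hh$ is compact. Hence, for real $k$ and complex $t$, the spectrum of $H(p)$ in the upper half-plane $\C_+$ consists of isolated eigenvalues of finite algebraic multiplicity.

For real $p$, the kernel of $e^{-H(p)}$ is dominated by a multiple of the heat kernel of $\mathcal C$. Therefore, for a bounded interval $J$ and a set $\mathcal O\subset\mathcal C$, the Hilbert--Schmidt norm satisfies
\begin{equation}\label{eq:HS}
\|\one_J(H(p))\,\one_{\mathcal O}\|_2^2\le C\operatorname{vol}\mathcal O~,
\end{equation}
with $C$ depending only on $J$, on the dimensions, and on a bound for $\|V+tU\|_\infty$. We shall use without comment that the spectral projections of a measurable family of self-adjoint operators, including those onto the three spectral types, are weakly measurable \cite[Section V.1]{CL}.

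\begin{lemma}\label{l:ucp}
Let $p$ be real. If $Bf(H(p))\varphi=0$ for all bounded Borel functions $f$, then $\varphi=0$. In other words, the range of $B$ is cyclic. In particular, $B$ annihilates no eigenvector.
\end{lemma}
\begin{proof}
Let $\varphi_R=\one_{[-R,R]}(H(p))\varphi$. The function $e^{ik\cdot y}\cosh(s\sqrt{H(p)})\varphi_R$ of $(s,x,y)\in\R^{1+m+d}$ is annihilated by $-\partial_s^2-\Delta+V+tU$, and it vanishes on a non-empty open set. By unique continuation \cite[Section XIII.13]{RS} it vanishes identically. Hence $\varphi_R=0$ for all $R$.
\end{proof}

\paragraph{Boundary values} We need three known facts. Let $\mathcal T_\rho=\{s\in\C:|\Re s|<\Im s<\rho\}$.

\begin{lemma}[Privalov]\label{l:priv}
Let $F\subset\R$ have positive outer measure and diameter at most $\rho$. If $f$ is bounded and holomorphic on $F+\mathcal T_\rho$, and $f(t+i\epsilon)\to0$ as $\epsilon\downarrow0$ for every $t\in F$, then $f\equiv0$.
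\end{lemma}
\noindent Indeed, $F+\mathcal T_\rho=\{\operatorname{dist}(\Re z,F)<\Im z<\rho\}$ is a Jordan domain with rectifiable boundary. A non-zero bounded holomorphic function on such a domain has non-zero non-tangential limits almost everywhere \cite[Chapter VI]{GM}.

\begin{lemma}[{\cite[Section 6.1]{Ya}, \cite[Lemma 3.1]{AENSS}}]\label{l:weak}
Let $L$ be self-adjoint and let $A,A'$ be Hilbert--Schmidt. For almost every $E$, the limit $A^*(L-E-i0)^{-1}A'$ exists in the Hilbert--Schmidt norm. With an absolute constant $C$,
\[ \mes\big\{E:\|A^*(L-E-i0)^{-1}A'\|_2>\lambda\big\}\le C\lambda^{-1}\|A\|_2\|A'\|_2~,\qquad\lambda>0~.\]
\end{lemma}

\begin{lemma}[spectral averaging, {\cite[Section 4]{CH}}]\label{l:av}
Let $L$ be self-adjoint, and let $\mathcal N\subset\R$ be a Borel null set. Then $\one_{\mathcal N}(L+tB^2)B=0$ for almost every $t$.
\end{lemma}

\paragraph{A perturbation lemma} The next statement does not require the eigenvalue to be isolated.

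\begin{lemma}\label{l:pert}
Let $H=H(p)$ with $p$ real. Let $E$ be an eigenvalue whose eigenprojection $P$ has rank $r<\infty$ and satisfies $PUP=\mu P$, $\mu>0$. If $\rho$ is small enough, then for $s\in\mathcal T_\rho$ the boundary of the disc
\[ \Delta_s=\{z:|z-E-\mu s|<\mu|s|/2\}\subset\C_+ \]
lies in the resolvent set of $H+sU$. The corresponding Riesz projection $\Pi(s)$ has rank $r$ and is holomorphic in $s$. As $s\to0$ in $\mathcal T_\rho$,
\[ \|(H+sU-E)\Pi(s)\|\to0~,\qquad \tr(v_1\Pi(s))\to\tr(v_1P)~.\]
\end{lemma}
\begin{proof}
Let $Q=1-P$ and $G(z)=(H-z)^{-1}$. Below $z\in\partial\Delta_s$, and all limits are uniform in $z$. We have $\Im z\ge\mu|s|/5$ and $|z-E|\le2\mu|s|$. The operators $sQG(z)$ are thus uniformly bounded. By the spectral theorem and dominated convergence, they and their adjoints tend to zero strongly. Since $UP$ and $UG(i)$ are compact, and $UQG(z)=UG(i)(Q+(z-i)QG(z))$, we get
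\begin{equation}\label{eq:small}
\|sUQG(z)\|+\|sQG(z)UP\|\to0~.
\end{equation}
Compare $H+sU$ with $H+s\mu P$, whose resolvent $G_s(z)=(E+\mu s-z)^{-1}P+QG(z)$ has norm $O(1/|s|)$. We have
\[ s(U-\mu P)G_s(z)=N+sUQG(z)~,\qquad N=\frac{s\,QUP}{E+\mu s-z}~.\]
Here $\|N\|=O(1)$ and $N^2=0$, and $\|G_s(z)N\|=o(1/|s|)$ by (\ref{eq:small}). Therefore
\[ (H+sU-z)^{-1}=G_s(z)(1+N+o(1))^{-1}=G_s(z)(1-N+o(1))=G_s(z)+o(1/|s|)~.\]
Integration over $\partial\Delta_s$ gives $\|\Pi(s)-P\|\to0$, so the rank is $r$. Integration against $z-E$ gives $\|(H+sU-E)\Pi(s)\|=O(|s|)$. It follows that $(H-i)\Pi(s)\to(H-i)P$, whence $v_1\Pi(s)\to v_1P$ in norm. The ranks are bounded, so the traces converge. Finally, $\Pi(s)$ is holomorphic because the contour can be kept fixed locally in $s$.
\end{proof}

\section{Proof of Theorem~\ref{thm:1}}\label{s:1}

The proof consists of three claims. The first one replaces the analytic band functions of the periodic theory.

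\begin{cl}\label{cl:lip}
There exist countably many compact sets $S_j\subset\R^{d+1}$, Lipschitz functions $e_j:\R^{d+1}\to\R$, and a Borel set $\mathcal G\subset\R^{d+1}$ of full measure with the following properties.
\begin{enumerate}
\item[(a)] For every real $p$, the set of eigenvalues of $H(p)$ is $\{e_j(p):S_j\ni p\}$.
\item[(b)] If $p\in\mathcal G\cap S_j$, then $e_j$ is differentiable at $p$, the projection $P$ onto $\ker(H(p)-e_j(p))$ has finite rank, and
\begin{equation}\label{eq:HF}
PvP=\nabla_ke_j(p)\,P~,\qquad PUP=\partial_te_j(p)\,P~,\qquad\partial_te_j(p)>0~.
\end{equation}
\end{enumerate}
\end{cl}
\begin{proof}
Let $(\varphi_a)$ be a dense sequence in the unit sphere of $\hh$. For $j=(a,N)$ with $N\ge4$, let $\Lambda_j$ be the set of $(p,E)\in[-N,N]^{d+2}$ for which there exists $\psi\in\mathcal D$ with
\begin{equation}\label{eq:near}
H(p)\psi=E\psi~,\qquad\|\psi-\varphi_a\|\le1/N~.
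\end{equation}
These $\psi$ are bounded in $\mathcal D$, and (\ref{eq:near}) survives weak limits. Hence $\Lambda_j$ is compact. For eigenvectors $\psi,\psi'$ of $H(p),H(p')$ with eigenvalues $E,E'$, we have
\begin{equation}\label{eq:diff}
(E'-E)\langle\psi,\psi'\rangle=\langle(H(p')-H(p))\psi,\psi'\rangle~.
\end{equation}
If both satisfy (\ref{eq:near}), then $|\langle\psi,\psi'\rangle|\ge1/4$, and (\ref{eq:expand}) gives $|E'-E|\le C_N|p'-p|$. Thus $\Lambda_j$ is the graph of a Lipschitz function on a compact set $S_j$. Extend it to a Lipschitz function $e_j$ on $\R^{d+1}$. This proves (a).

By the theorems of Lebesgue and Rademacher, there is a Borel set $\mathcal G$ of full measure whose points $p$ have three properties: $p$ is a density point of every $S_j$ containing it; all the $e_j$ are differentiable at $p$; and $\nabla e_j(p)=\nabla e_l(p)$ whenever $e_j(p)=e_l(p)$.

Let $p\in\mathcal G\cap S_j$ and $E=e_j(p)$. Fix a unit vector $\psi_0\in\operatorname{Ran}P$ and a direction $\xi=(h,s)$, $|\xi|=1$. For any large $N$, choose $l=(a,N)$ with $\|\psi_0-\varphi_a\|\le1/N$; then $(p,E)\in\Lambda_l$. As $p$ is a density point, there are $p_n\in S_l$ with $p_n\to p$ and $(p_n-p)/|p_n-p|\to\xi$. Along a subsequence, the corresponding vectors $\psi_n$ from (\ref{eq:near}) converge weakly to some $\psi\in\operatorname{Ran}P$ with $\|\psi-\psi_0\|\le2/N$. Apply (\ref{eq:diff}) to an arbitrary $\varphi\in\operatorname{Ran}P$ and to $\psi_n$, divide by $|p_n-p|$, and pass to the limit:
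\[ (\xi\cdot\nabla e_j(p))\,\langle\varphi,\psi\rangle=\langle(h\cdot v+sU)\varphi,\psi\rangle~.\]
Letting $N\to\infty$, we get the same identity with $\psi_0$ in place of $\psi$. This proves both equalities in (\ref{eq:HF}). By Lemma~\ref{l:ucp}, $\partial_te_j(p)>0$. Since $PUP$ is compact, $P$ has finite rank.
\end{proof}

In the next two claims we freeze $k'=(k_2,\dots,k_d)\in\R^{d-1}$, and write $\kappa=k_1$ and $H(\kappa,t)=H_t(\kappa,k')$.

\begin{cl}\label{cl:flat}
There do not exist a disc $D\subset\C$, an interval $J\subset\R$ and a holomorphic function $\zeta:D\to\C_+$ such that $\zeta(t)$ is an eigenvalue of $H(\kappa,t)$ for all $(\kappa,t)\in J\times D$.
\end{cl}
\begin{proof}
For real $\kappa$, consider the compact operators $K(z,\kappa)=B(H(\kappa,0)-z)^{-1}B$ and the set
\[ X_\kappa=\{(z,\lambda)\in\C_+\times(\C\setminus\{0\}):\lambda\in\sigma(K(z,\kappa))\}~.\]
Locally, $X_\kappa$ is the zero set of a monic polynomial in $\lambda$ with coefficients holomorphic in $z$. Hence it is a closed analytic curve in $\C_+\times(\C\setminus\{0\})$. If $z\in\C_+$ is an eigenvalue of $H(\kappa,t)$, then $t\ne0$ and $(z,-1/t)\in X_\kappa$. By the analytic Fredholm theorem, a given point $(z,\lambda)$ lies in $X_\kappa$ either for all real $\kappa$ or only for a discrete set of them.

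We first show, following Thomas \cite{Th}, that the second alternative holds whenever $z$ lies in
\[ O=\{z:\Re z<-R,\ 0<\Im z<1\}~,\]
with $R$ large. For $\kappa=\pi+i\beta$, $\beta\ge0$, the operator $H(\kappa,0)-V-z$ is a Fourier multiplier with symbol
\[ |\xi|^2+|2\pi n'+k'|^2+((2n_1+1)\pi+i\beta)^2-z~,\qquad\xi\in\R^m,\ (n_1,n')\in\Z^d~.\]
The modulus of the symbol is at least $\max(R-\beta^2,2\pi\beta-1)$. For large $R$ this exceeds $\|V\|_\infty+1$ for all $\beta\ge0$, and it tends to infinity with $\beta$. Thus $K(z,\cdot)$ is holomorphic near the connected set $\R\cup(\pi+i[0,\infty))$, and $\|K(z,\pi+i\beta)\|\to0$. The analytic Fredholm theorem gives the assertion.

Now suppose that $\zeta$ exists. The curve $t\mapsto(\zeta(t),-1/t)$ lies in $X_\kappa$ for $\kappa\in J$, hence for all real $\kappa$. Let $X$ be an irreducible component of $X_0$ containing a piece of it (see \cite{Ch} for the basic properties of analytic sets). The analytic subset $X\cap X_\kappa$ of $X$ is one-dimensional, so $X\subset X_\kappa$ for all real $\kappa$. Consequently $X$ has no points over $O$. Put
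\[ \phi(z)=\max\{\log|\lambda|:(z,\lambda)\in X\}~,\qquad\max\varnothing=-\infty~.\]
This function is subharmonic in $\C_+$, for the same reason as the logarithm of the spectral radius \cite{Ve}. Indeed, it is upper semicontinuous, since $X$ is closed and $|\lambda|\le\|K(z,0)\|$ on $X$. If $\phi(z_0)=\log|\lambda_0|$ with $(z_0,\lambda_0)\in X$, take a Puiseux parametrisation $w\mapsto(z_0+w^q,\lambda(w))$ of a branch of $X$ through this point. Then $\phi(z_0+w^q)\ge\log|\lambda(w)|$. The right-hand side is harmonic, so averaging over small circles gives the sub-mean value inequality at $z_0$.

Thus $\phi$ is subharmonic, is not identically $-\infty$, and equals $-\infty$ on the open set $O$. This is impossible.
\end{proof}

\begin{cl}\label{cl:vel}
The Borel set $\mathcal Z=\bigcup_j\{p\in\mathcal G\cap S_j:\partial_{k_1}e_j(p)=0\}$ has measure zero.
\end{cl}
\begin{proof}
Assume the contrary. By Fubini's theorem, for some $k'$ there are uncountably many $\kappa$ for which the set $F_\kappa=\{t:(\kappa,k',t)\in\mathcal Z\}$ has positive measure. To a non-zero Riesz projection $\Pi$ of finite rank of an operator $H=H(\kappa,t')$ we associate
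\begin{equation}\label{eq:f12}
\zeta=\frac{\tr(H\Pi)}{\tr\Pi}~,\qquad f_1=\tr(v_1\Pi)~,\qquad f_2=(H-\zeta)\Pi~.
\end{equation}

First fix one of these $\kappa$. For $t\in F_\kappa$, choose an eigenvalue $E_t$ of $H(\kappa,t)$ with $Pv_1P=0$. By (\ref{eq:HF}), Lemma~\ref{l:pert} applies. It provides a rational $\rho_t>0$ and Riesz projections $\Pi_t(t')$ of $H(\kappa,t')$, holomorphic in $t'\in t+\mathcal T_{\rho_t}$, for which $\zeta\to E_t$, $f_1\to0$ and $\|f_2\|\to0$ as $t'\to t$. Decreasing $\rho_t$, we may assume that $|f_1|,\|f_2\|\le1$ in this triangle. Choose also a point $t_*\in\mathbb Q+i\mathbb Q$ in $t+\mathcal T_{\rho_t/2}$.

The operator $H(\kappa,t_*)$ has only countably many eigenvalues in $\C_+$, so the triple $(\rho_t,t_*,\Pi_t(t_*))$ takes countably many values. It is therefore constant on a set $F\subset F_\kappa$ of positive outer measure. Let $\rho$ be the common value of $\rho_t$; then $\operatorname{diam}F\le\rho$. For $t_1,t_2\in F$, the projections $\Pi_{t_1}$ and $\Pi_{t_2}$ correspond to the same isolated part of the spectrum at $t_*$. Hence they agree near $t_*$, and so on the intersection of their triangles, which is convex. They thus define a single holomorphic function $\Pi$ on $F+\mathcal T_\rho$. Lemma~\ref{l:priv}, applied to $f_1$ and to the matrix elements of $f_2$, shows that $f_1\equiv0$ and $f_2\equiv0$.

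In particular, $\Pi(t_*)$ corresponds to a single eigenvalue in $\C_+$. Choose a disc $\Delta\Subset\C_+$ containing it, whose closure contains no other point of the spectrum of $H(\kappa,t_*)$. Next choose complex discs $D_1\ni\kappa$ and $D_2\ni t_*$ such that $\partial\Delta$ lies in the resolvent set of $H(\kappa',t')$ for all $(\kappa',t')\in D_1\times D_2$. All three discs can be taken with rational centres and radii. The Riesz projection associated with $\Delta$ has constant finite rank $r$, and defines holomorphic functions (\ref{eq:f12}) on $D_1\times D_2$. At $(\kappa,t')$ with $t'$ near $t_*$, this projection equals $\Pi(t')$. Hence $f_1$ and $f_2$ vanish on $\{\kappa\}\times D_2$.

Now let $\kappa$ vary. Some triple $(\Delta,D_1,D_2)$ occurs for uncountably many $\kappa$, so for this triple $f_1$ and $f_2$ vanish on all of $D_1\times D_2$. By first-order perturbation theory for the mean of a group of eigenvalues \cite[Sections II.2 and VII.1]{Ka}, $\partial_\kappa\zeta=f_1/r=0$. Thus $\zeta$ depends only on the coupling. Since $f_2=0$, it is an eigenvalue in $\Delta$ throughout $D_1\times D_2$. This contradicts Claim~\ref{cl:flat}.
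\end{proof}

Call $t$ \emph{regular} if $(k,t)\in\mathcal G\setminus\mathcal Z$ for almost every $k$. By Claim~\ref{cl:vel}, almost every $t$ is regular. Fix such a $t$ and a Borel null set $\mathcal N\subset\R$. The derivative of a Lipschitz function of one variable vanishes almost everywhere on the preimage of $\mathcal N$. Apply this to $e_j(\cdot,t)$ on the lines parallel to the $k_1$-axis. By regularity, the set $\{k:(k,t)\in S_j,\ e_j(k,t)\in\mathcal N\}$ is null for every $j$. Hence
\begin{equation}\label{eq:null}
\mes\{k:H_t(k)\text{ has an eigenvalue in }\mathcal N\}=0~.
\end{equation}
Therefore $\one_{\mathcal N}(H_t)$ vanishes on $\mathcal H_t^{\rm pp}$, which is the asserted absolute continuity. An eigenvalue $E$ of $H_t$ would be an eigenvalue of $H_t(k)$ for a set of $k$ of positive measure, contrary to (\ref{eq:null}) with $\mathcal N=\{E\}$. \qed

\section{Proof of Theorem~\ref{thm:2}}\label{s:2}

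Fix a regular $t$ and omit it from the notation. For almost every $k$, each eigenprojection $P=P(k,E)$ of $H(k)$ satisfies $PvP=wP$ with a non-zero vector $w=w(k,E)$. Let $\psi(k)$ be the Floquet transform of $\psi$, normalised so that $\int\|\psi(k)\|^2dk=1$.

The orbit of $\psi(k)$ under $e^{-i\tau H(k)}$ is precompact in $\hh$. Hence $\sup_\tau\|\one_{\{|x|>R\}}e^{-i\tau H(k)}\psi(k)\|\to0$ as $R\to\infty$, and the tightness of $\mathbf x_\tau$ follows by dominated convergence, as in \cite{DS}.

Next, fix $\xi\in\R^d$ and $\varphi\in\operatorname{Ran}P(k,E)$. The vector $\xi\cdot(v-w)\varphi$ is orthogonal to $\ker(H(k)-E)$. Given $\delta>0$, we can therefore find $\varphi'\in\mathcal D$ with $\|\xi\cdot(v-w)\varphi-(H(k)-E)\varphi'\|\le\delta$. By (\ref{eq:expand}),
\[ \big\|\big(H(k+\xi/\tau)-E-\xi\cdot w/\tau\big)(\varphi-\varphi'/\tau)\big\|\le\delta/\tau+O(\tau^{-2})~.\]
As $\delta$ is arbitrary, Duhamel's formula gives
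\begin{equation}\label{eq:zeno}
e^{i\tau H(k+\xi/\tau)}e^{-i\tau H(k)}\varphi\longrightarrow e^{i\xi\cdot w}\varphi~,\qquad\tau\to\infty~.
\end{equation}
The operator $e^{-ih\cdot y}He^{ih\cdot y}$ has fibres $H(k+h)$, and $e^{ih\cdot y}\to1$ strongly as $h\to0$. Taking $h=\xi/\tau$ and using (\ref{eq:zeno}) and dominated convergence, we obtain
\[ \mathbb E\,e^{i\xi\cdot\mathbf y_\tau/\tau}=\langle\psi,e^{i\tau H}e^{i\xi\cdot y/\tau}e^{-i\tau H}\psi\rangle\longrightarrow\int\sum_E\|P(k,E)\psi(k)\|^2\,e^{i\xi\cdot w(k,E)}\,dk~.\]
The limit is the characteristic function of a probability measure with no atom at the origin. \qed

\section{On solutions without flux}\label{s:flux}

Let $m=1$, let $V_\omega$ be stationary, and fix $k\in\R^d$. Denote by $L=L_\omega$ the fibre of $-\Delta+V_\omega$ at $k$, by $G(z)$ its resolvent, and by $\mathsf E(\cdot)$ its spectral projections. Let $\chi_n$ be the indicator of the slab $\{|x-2Mn|<M\}\subset\mathcal C$, so that $B=B\chi_0$. We replace $\theta$ by $\theta^{2M}$, which shifts the slabs by one.

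Fix a bounded interval $I$ and a bounded open interval $J\supset\bar I$. By (\ref{eq:HS}), the operators $A_n=\mathsf E(J)\chi_n$ satisfy $\|A_n\|_2\le C$, uniformly in $n$ and $\omega$. We have
\begin{equation}\label{eq:split}
\chi_nG(z)\chi_l=A_n^*G(z)A_l+\chi_nG(z)\mathsf E(\R\setminus J)\chi_l~,
\end{equation}
and the last term is compact, holomorphic and uniformly bounded near $I$. By Lemma~\ref{l:weak}, for almost every $E\in I$ all the limits $G_{nl}(E)=\chi_nG(E+i0)\chi_l$ exist in norm and are compact. Moreover,
\begin{equation}\label{eq:weak}
\mes\{E\in I:\|G_{nl}(E)\|>\lambda\}\le C/\lambda~,
\end{equation}
uniformly in $n,l,\omega$. For $g\in\chi_l\hh$, define the outgoing solution $u_g$ by $\chi_nu_g=G_{nl}(E)g$. Local elliptic estimates show that $G(E+i\epsilon)g\to u_g$ in $H^2_{\rm loc}$, and $(L-E)u_g=g$. Let $\Gamma_l(E)=\Im G_{ll}(E)\ge0$. The sources which emit no flux form the space
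\[ N_l(E)=\{g\in\chi_l\hh:\Gamma_l(E)g=0\}=\{g\in\chi_l\hh:\lim_{\epsilon\downarrow0}\epsilon\|G(E+i\epsilon)g\|^2=0\}~.\]

\begin{prop}\label{p:flux}
For almost every $(E,\omega)\in\R\times\Omega$, and every $g\in N_0(E)$, the solution $u_g$ lies in $\mathcal D$.
\end{prop}

For lattice strips, a statement of this kind follows from the theory of Kotani and Simon \cite{KS}. Here there are infinitely many channels, and we argue differently. The first step uses no stationarity.

\begin{lemma}\label{l:meas}
Fix $\omega$ and $l$. Let $Q(E)$, $E\in I$, be a measurable family of compact operators with $\operatorname{Ran}Q(E)\subset N_l(E)$. Then $\|G_{nl}(E)Q(E)\|\to0$ in measure on $I$ as $n\to\infty$.
\end{lemma}
\begin{proof}
Since $\chi_n\to0$ strongly, the contribution of the last term in (\ref{eq:split}) tends to zero for every $E$. It remains to estimate $F_n(E)Q(E)$, where $F_n(E)=A_n^*G(E+i0)A_l$.

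The measure $\sigma=\|\mathsf E(\cdot)A_l\|_2^2$ is finite, and its absolutely continuous part has density $\pi^{-1}\tr\Gamma_l$ on $I$. Let $\delta>0$. The space of compact operators is separable. Hence we can find finitely many disjoint compact sets $I_j\subset I$ and operators $Q_j$ such that the $I_j$ cover $I$ up to measure $\delta$, carry no singular part of $\sigma$, and $\|Q(E)-Q_j\|\le\delta$ on $I_j$.

The measures $\sigma_j=\|\mathsf E(\cdot)A_lQ_j\|_2^2$ are absolutely continuous with respect to $\sigma$. As $\Gamma_l(E)Q(E)=0$,
\[ \sigma_j(I_j)=\frac1\pi\int_{I_j}\|\Gamma_l(E)^{1/2}(Q_j-Q(E))\|_2^2\,dE\le\delta^2\sigma(I_j)~.\]
Choose disjoint open sets $O_j\supset I_j$ with $\sum_j\sigma_j(O_j)\le\delta^2(\sigma(\R)+1)$. For almost every $E\in I_j$,
\[\begin{split} F_n(E)Q(E)={}&F_n(E)(Q(E)-Q_j)+(\mathsf E(O_j)A_n)^*G(E+i0)\,\mathsf E(O_j)A_lQ_j\\
&+A_n^*(L-E)^{-1}\mathsf E(\R\setminus O_j)A_lQ_j~.\end{split}\]
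By Lemma~\ref{l:weak}, the norm of the first term exceeds $\lambda$ on a set of total measure at most $C\delta/\lambda$. By the same lemma and the Cauchy--Schwarz inequality, the corresponding measure for the second term is at most
\[ \frac C\lambda\sum_j\|\mathsf E(O_j)A_n\|_2\,\sigma_j(O_j)^{1/2}\le\frac C\lambda\|A_n\|_2\Big(\sum_j\sigma_j(O_j)\Big)^{1/2}\le\frac{C'\delta}\lambda~.\]
The third term tends to zero for every $E\in I_j$, because $A_n^*\to0$ strongly and the remaining factor is compact. Thus $\limsup_n\mes\{E\in I:\|F_n(E)Q(E)\|>3\lambda\}\le\delta+C''\delta/\lambda$, and we let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:flux}]
It suffices to consider $E\in I$. Let $\eta(x)$ be smooth, equal to $0$ for $x\le-M/2$ and to $1$ for $x\ge M/2$. Put $\eta_n(x)=\eta(x-2Mn)$. For $n>l$, define
\[ \Phi_{n,l}:\chi_l\hh\to\chi_n\hh~,\qquad\Phi_{n,l}\,g=[L,\eta_n]u_g=-2\eta_n'\partial_xu_g-\eta_n''u_g~.\]
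Since $(L-E)u_g=0$ in the $n$-th slab, the Caccioppoli inequality gives
\begin{equation}\label{eq:cacc}
\|\Phi_{n,l}\,g\|\le C\|G_{nl}(E)g\|~.
\end{equation}
In particular, $\Phi_{n,l}$ is compact.

Let $g_\epsilon=[L,\eta_n]G(E+i\epsilon)g$. Then $g_\epsilon\to\Phi_{n,l}\,g$ in $\chi_n\hh$. As $\eta_ng=0$, we have
\begin{equation}\label{eq:repr}
G(E+i\epsilon)g_\epsilon=\eta_nG(E+i\epsilon)g~,\qquad\text{and in the limit}\qquad u_{\Phi_{n,l}g}=\eta_nu_g~.
\end{equation}
The second identity implies that $\Phi_{n',n}\Phi_{n,l}=\Phi_{n',l}$ for $n'>n>l$. The first one implies that
\[ \sqrt\epsilon\,\|G(E+i\epsilon)\Phi_{n,l}\,g\|\le\sqrt\epsilon\,\|G(E+i\epsilon)g\|+\sqrt\epsilon\,\|G(E+i\epsilon)\chi_n\|\,\|g_\epsilon-\Phi_{n,l}\,g\|~.\]
Here $\epsilon\|G(E+i\epsilon)\chi_n\|^2=\|\Im\chi_nG(E+i\epsilon)\chi_n\|$ stays bounded. Therefore $\Phi_{n,l}N_l\subset N_n$.

It follows that the functions
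\[ a_n(E,\omega)=\log\|\Phi_{n,0}|_{N_0}\|\in[-\infty,\infty) \]
are subadditive: $a_{n+l}(E,\omega)\le a_n(E,\omega)+a_l(E,\theta^n\omega)$. By (\ref{eq:weak}) and (\ref{eq:cacc}), their positive parts are bounded in $L^1(I\times\Omega)$, uniformly in $n$. Apply Lemma~\ref{l:meas} with $l=1$ to the composition $Q$ of the orthogonal projection onto $N_0$ with $\Phi_{1,0}$. Together with (\ref{eq:cacc}) and $\Phi_{n,0}=\Phi_{n,1}\Phi_{1,0}$, this shows that $a_n\to-\infty$ in measure on $I\times\Omega$. Consequently $\int_Ya_n\to-\infty$ for every set $Y\subset I\times\Omega$ of positive measure.

By Kingman's theorem \cite{Ki}, $a_n/n$ converges almost everywhere to an invariant function $\gamma$, and $\int_Y\gamma=\inf_nn^{-1}\int_Ya_n$ for every invariant set $Y$. Taking $Y=\{\gamma\ge0\}$, we see that $\gamma<0$ almost everywhere.

By (\ref{eq:weak}) and the Borel--Cantelli lemma, almost everywhere $\|G_{n+1,n}(E)\|\le n^2$ for large $n$. By (\ref{eq:repr}), $\chi_{n+1}u_g=G_{n+1,n}(E)\Phi_{n,0}\,g$. Hence, for all $g\in N_0$, $\|\chi_nu_g\|$ decays exponentially as $n\to+\infty$. The reflected family $V_\omega(-x,y)$ is also stationary, so the same holds as $n\to-\infty$. Thus $u_g\in\hh$, and the equation $(L-E)u_g=g$ gives $u_g\in\mathcal D$.
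\end{proof}

\section{Proof of Theorem~\ref{thm:3}}\label{s:3}

We first exclude singular continuous spectrum in the fibres, by the method of Simon and Wolff \cite{SW}. The notation is that of Section~\ref{s:flux}.

\begin{cl}\label{cl:sc}
For every $k$, almost every $\omega$ and almost every $t$, the operator $L_\omega+tU$ has no singular continuous spectrum.
\end{cl}
\begin{proof}
Fix $\omega$ such that, for $E$ outside a Borel null set $\mathcal N$, the limits $G_{nl}(E)$ exist and the conclusion of Proposition~\ref{p:flux} holds. By Lemma~\ref{l:av}, $\one_{\mathcal N}(L+tU)B=0$ for almost every $t$. Fix such a $t\ne0$. Let $K(z)=BG(z)B$, so that
\[ B(L+tU-z)^{-1}B=(1+tK(z))^{-1}K(z)~.\]
Let $E\notin\mathcal N$. If $1+tK(E+i0)$ is invertible, then the left-hand side stays bounded as $z=E+i\epsilon\to E$. The set of such $E$ carries no singular part of the spectral measure of any vector $B\varphi$.

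Otherwise, by compactness, $tK(E+i0)f=-f$ for some $f\ne0$. Then $g=Bf$ satisfies
\[ \langle g,\Gamma_0(E)g\rangle=\Im\langle f,K(E+i0)f\rangle=0~.\]
Thus $g\in N_0(E)$ and $u_g\in\mathcal D$. Moreover, $tBu_g=-f$, so $u_g\ne0$ and $(L+tU-E)u_g=0$. Hence $E$ is one of the countably many eigenvalues of $L+tU$.

We have shown that the spectral measure of no vector $B\varphi$ has a singular continuous part. By Lemma~\ref{l:ucp}, these vectors generate $\hh$.
\end{proof}

By Fubini's theorem, $\mathcal H_t^{\rm sc}=\{0\}$ for almost every $\omega$ and almost every $t$. For each $\omega$ we also discard the null set of $t$ which are not regular for $V_\omega$. Then $H$ is absolutely continuous on $\mathcal H_t^{\rm pp}$ by Theorem~\ref{thm:1}, and hence on the whole space.

It suffices to verify (\ref{eq:ball}) separately on $\mathcal H_t^{\rm pp}$ and on $\mathcal H_t^{\rm ac}$. For a unit vector in $\mathcal H_t^{\rm pp}$, let $\nu$ be the limiting distribution from Theorem~\ref{thm:2}. For $\tau\ge\sqrt\delta\,T$, the inequality $|y|\le\delta T$ implies $|y|/\tau\le\sqrt\delta$. The upper limit in (\ref{eq:ball}) is thus at most $\sqrt\delta+\nu\{|w|\le\sqrt\delta\}$, which tends to zero with $\delta$.

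On $\mathcal H_t^{\rm ac}$ we use the standard bound for absolutely continuous states. Let $\varphi\in\hh$ have spectral density, with respect to $H(k)$, bounded by $b$ and supported in a bounded interval $J$. By Plancherel's theorem, $\int_\R|\langle f,e^{-i\tau H(k)}\varphi\rangle|^2d\tau\le2\pi b\|\one_J(H(k))f\|^2$ for every $f\in\hh$. Sum this over an orthonormal basis of $L^2(\{|x|\le\delta T\})$ and use (\ref{eq:HS}):
\[ \frac1T\int_0^T\|\one_{\{|x|\le\delta T\}}e^{-i\tau H(k)}\varphi\|^2d\tau\le Cb\delta~.\]
Such $\varphi$ are dense in the absolutely continuous subspace of $H(k)$. For every vector in this subspace, the left-hand side therefore tends to zero when $T\to\infty$ and then $\delta\to0$. Integration over $k$, with Fatou's lemma and dominated convergence, completes the proof of (\ref{eq:ball}). \qed

\begin{proof}[Proof of Corollary~\ref{cor}]
Adding $tU$ to (\ref{eq:alloy}) replaces $\omega_0$ by $\omega_0+t$. By Theorem~\ref{thm:1}, and by Theorem~\ref{thm:3} when $m=1$, the asserted properties hold for almost every $(\omega_n)_{n\ne0}$ and Lebesgue-almost every value of $\omega_0$. They define measurable events, since it is enough to check (\ref{eq:ball}) on a countable dense set of $\psi$. The distribution of $\omega_0$ is absolutely continuous, so these events have probability one.
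\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AENSS} M. Aizenman, A. Elgart, S. Naboko, J. Schenker, G. Stolz, Moment analysis for localization in random Schr\"odinger operators, Invent. Math. 163 (2006).
\bibitem{AK} J. Asch, A. Knauf, Motion in periodic potentials, Nonlinearity 11 (1998).
\bibitem{BDKMY} A. Black, D. Damanik, P. Kuchment, T. Malinovitch, G. Young, Directional ballistic transport in quantum waveguides, arXiv:2601.13471.
\bibitem{BDMY} A. Black, D. Damanik, T. Malinovitch, G. Young, Directional ballistic transport for partially periodic Schr\"odinger operators on $\Z^2$, arXiv:2311.08612.
\bibitem{CL} R. Carmona, J. Lacroix, Spectral Theory of Random Schr\"odinger Operators, Birkh\"auser, 1990.
\bibitem{Ch} E. M. Chirka, Complex Analytic Sets, Kluwer, 1989.
\bibitem{CH} J.-M. Combes, P. D. Hislop, Localization for some continuous, random Hamiltonians in $d$-dimensions, J. Funct. Anal. 124 (1994).
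\bibitem{DS} E. B. Davies, B. Simon, Scattering theory for systems with different spatial asymptotics on the left and right, Comm. Math. Phys. 63 (1978).
\bibitem{F18} N. Filonov, Absolute continuity of the spectrum of two-dimensional Schr\"odinger operator with partially periodic coefficients, St. Petersburg Math. J. 29 (2018).
\bibitem{F19} N. Filonov, Absence of the eigenvalues in the spectra of operators with partially periodic coefficients, J. Spectr. Theory 9 (2019).
\bibitem{FK} N. Filonov, F. Klopp, Absolute continuity of the spectrum of a Schr\"odinger operator with a potential which is periodic in some directions and decays in others, Doc. Math. 9 (2004).
\bibitem{GM} J. B. Garnett, D. E. Marshall, Harmonic Measure, Cambridge University Press, 2005.
\bibitem{HR} V. Hoang, M. Radosz, Absence of bound states for waveguides in two-dimensional periodic structures, J. Math. Phys. 55 (2014).
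\bibitem{Ka} T. Kato, Perturbation Theory for Linear Operators, 2nd ed., Springer, 1976.
\bibitem{Ki} J. F. C. Kingman, Subadditive ergodic theory, Ann. Probab. 1 (1973).
\bibitem{KLS} A. Klein, J. Lacroix, A. Speis, Localization for the Anderson model on a strip with singular potentials, J. Funct. Anal. 94 (1990).
\bibitem{KS} S. Kotani, B. Simon, Stochastic Schr\"odinger operators and Jacobi matrices on the strip, Comm. Math. Phys. 119 (1988).
\bibitem{Kr} H. Kr\"uger, Absolutely continuous spectrum for quasi-periodic Schr\"odinger operators, arXiv:1306.4395.
\bibitem{Ku} P. Kuchment, An overview of periodic elliptic operators, Bull. Amer. Math. Soc. 53 (2016).
\bibitem{LWW} H. Leschke, S. Warzel, A. Weichlein, Energetic and dynamic properties of a quantum particle in a spatially random magnetic field with constant correlations along one direction, Ann. Henri Poincar\'e 7 (2006).
\bibitem{RS} M. Reed, B. Simon, Methods of Modern Mathematical Physics IV, Academic Press, 1978.
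\bibitem{SW} B. Simon, T. Wolff, Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians, Comm. Pure Appl. Math. 39 (1986).
\bibitem{Th} L. E. Thomas, Time dependent approach to scattering from impurities in a crystal, Comm. Math. Phys. 33 (1973).
\bibitem{Ve} E. Vesentini, On the subharmonicity of the spectral radius, Boll. Un. Mat. Ital. (4) 1 (1968).
\bibitem{Ya} D. R. Yafaev, Mathematical Scattering Theory: General Theory, Amer. Math. Soc., 1992.
\end{thebibliography}

\end{document}
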